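\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\one}{\mathbf 1}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathcal R}
\newcommand{\T}{\mathcal T}
\newcommand{\sVec}{\mathrm{sVec}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\newcommand{\stmt}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\pf}{\medskip\noindent{\sl Proof}. }
\newcommand{\qedbox}{\hfill$\square$\medskip}

\begin{document}

\begin{center}
{\LARGE\bf Deligne's theorem on tensor categories\\[2mm] without duals}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{abstract}
Rigidity is removed from Deligne's theorem on tensor categories. A linear
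symmetric monoidal category maps faithfully to a rigid abelian one of
moderate growth, provided that its tensor product has no zero divisors and
each object is annihilated by a non-zero combination of permutations. In
characteristic zero this characterizes the representation categories of
affine supermonoid schemes, and shows that the comodules of any cotriangular
bialgebra form such a category.
\end{abstract}

\bigskip

An involutive solution of the Yang--Baxter equation (YBE),
\begin{equation}
\sigma_{12}\sigma_{23}\sigma_{12}=\sigma_{23}\sigma_{12}\sigma_{23},
\qquad \sigma^2=1,
\label{ybe}
\end{equation}
can replace the flip in every construction of multilinear algebra. Such
solutions come from triangular $R$-matrices, and they lead to generalized
commutative and Lie algebras \cite{Gu} and to cotriangular bialgebras
\cite{FRT}. A basic question is whether the resulting algebra can differ
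essentially from that of super vector spaces.

The natural setting is categorical. Let $k$ be a field. A {\em symmetric
category} will be a $k$-linear symmetric monoidal category with bilinear
$\otimes$ and $\one\neq0$. It is essentially small, except for the auxiliary
presheaf categories used below. We suppress associators and write $\sigma$ for
the symmetry. A {\em $\otimes$-functor} is a $k$-linear strong symmetric
monoidal functor. A {\em tensor category over $K$} is an abelian symmetric
category which is rigid (all objects have duals), whose objects have finite
length, and whose unit is simple with $\End(\one)=K$. An abelian symmetric
category has {\em moderate growth} if, for each $X$, the length of
$X^{\otimes n}$ is bounded by an exponential in $n$. Deligne's theorem says
that a tensor category of moderate growth over an algebraically closed field
$K$ of characteristic zero has an exact faithful $\otimes$-functor to the
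category $\sVec_K$ of finite dimensional super vector spaces
(\cite[0.5, 0.6]{De}; see \cite[\S6.4]{Co} for categories that are not
finitely generated).

This theorem has been extended in several directions. In characteristic $p$,
Frobenius exact categories were treated in \cite{CEO}, and the finite case of
the general conjecture of \cite{BEO} was recently proved in \cite{OA,CF}. In
characteristic zero, O'Sullivan \cite{OS} treated rigid categories that are
not abelian, and Derksen and Makam \cite{DM} studied categories with given
traces. All these results assume duals or traces. Etingof and Penneys
\cite{EP} deduce rigidity from a growth condition, but for semisimple
categories that already have weak duals. Without any duality much less is
available. The reconstruction of monoids in \cite{Sa} presupposes a fibre
functor, and \cite{Ha,Da} describe the Hilbert series attached to a single
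solution of (\ref{ybe}). Yet duals are missing in many natural examples, such
as bialgebras without antipode and solutions of (\ref{ybe}) that are not
skew-invertible. We know of no version of Deligne's theorem that covers them,
and we prove one here.

Call a symmetric category {\em integral} if $f\otimes g\neq0$ for all non-zero
morphisms $f,g$. Call an object $X$ {\em Schur-finite} if
$kS_n\to\End(X^{\otimes n})$ fails to be injective for some $n$, and a category
Schur-finite if all its objects are. We shall see that these two properties
suffice. A relation among permutations determines what the trace of a morphism
must be, up to a non-zero tensor factor, and integrality allows us to divide
by that factor.

We begin with a count that is classical in the theory of polynomial identities
\cite{La}. Let $P_n(X)$ be the image of $kS_n$ in $\End(X^{\otimes n})$.

\stmt{Lemma 1} {\em $X$ is Schur-finite if and only if $\dim P_n(X)\le c^n$
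for some $c$ and all $n$. Tensor products, direct sums and duals of
Schur-finite objects are Schur-finite.}

\pf The bound is sufficient because $c^n<n!$ for large $n$. Conversely, let
$0\neq a\in kS_m$ annihilate $X^{\otimes m}$. After multiplying by a
permutation, we may assume that the order-reversing permutation occurs in $a$.
Suppose that $s\in S_n$ has a decreasing subsequence of length $m$. Applying
the relation $a$ to these $m$ strands writes $s$, in $P_n(X)$, as a combination
of lexicographically smaller permutations. Hence $P_n(X)$ is spanned by the
permutations with no such subsequence. Each of them is a union of $m-1$
increasing subsequences, so it is determined by a colouring of its positions
and a colouring of its values. There are at most $(m-1)^{2n}$ of them.

If $c$ serves for both $X$ and $Y$, then $c^2$ serves for $X\otimes Y$ and $c$
serves for $X^*$. For $X\oplus Y$ we can take $4c$, since an endomorphism of
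$(X\oplus Y)^{\otimes n}$ has $4^n$ matrix blocks. \qedbox

The next lemma is a form of Cramer's rule. Similar uses of a relation among
permutations appear in Razmyslov's work on trace identities \cite{Ra} and in
\cite{EP}.

\stmt{Lemma 2} {\em Let $f:Y\to X$ be a morphism in an additive symmetric
category, with $X$ Schur-finite. There are a non-zero morphism $\alpha:U\to V$,
where $U$ and $V$ are tensor powers of $Y$ and $X$, and morphisms
$\pi:U\to Z\otimes Y$ and $\iota:Z\otimes X\to V$, such that}
\begin{equation}
\alpha\otimes f=(\iota\otimes f)(1_Z\otimes\sigma_{Y,X})(\pi\otimes f).
\label{cramer}
\end{equation}

\pf Let $n$ be minimal such that $a\,f^{\otimes n}=0$ for some non-zero
$a\in kS_n$. Then $n\ge1$, because $\one\neq0$. Multiplying on the left by a
permutation, we may assume that the identity occurs in $a$. Write $a=a'-a''$,
where $a'\neq0$ is the part of $a$ supported on $S_{n-1}$. By minimality
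$\alpha=a'f^{\otimes(n-1)}$ is non-zero, and
$\alpha\otimes f=a''f^{\otimes n}$.

Every permutation $s$ occurring in $a''$ has the form $u\,(n-1\;\,n)\,v$ with
$u,v\in S_{n-1}$. By naturality of $\sigma$, the morphism $s\,f^{\otimes n}$ is
the right-hand side of (\ref{cramer}) with
\[
Z=X^{\otimes(n-2)},\qquad \pi=(f^{\otimes(n-2)}\otimes1_Y)\,v,\qquad \iota=u.
\]
Take the direct sum of these objects $Z$ over all $s$, and absorb the
coefficients of $a''$ into $\iota$. If $a''=0$, take $Z=0$. \qedbox

An object is {\em flat} if tensoring with it is exact. Dualizable objects are
flat.

\stmt{Lemma 3} {\em Consider an abelian symmetric category with right exact
$\otimes$.

{\rm(a)} Let $f:Y\to X$ be a morphism of flat objects, with $X$ Schur-finite,
and let $E_f$ be the complex $0\to\ker f\to Y\to X\to\coker f\to0$. For
$\alpha$ as in Lemma 2, the chain map
$\alpha\otimes1:U\otimes E_f\to V\otimes E_f$ is null-homotopic.

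{\rm(b)} Suppose that $\one$ is simple. If $\alpha:U\to V$ is non-zero, $V$ is
dualizable and $\alpha\otimes1_H=0$, then $H=0$.}

\pf (a) Equation (\ref{cramer}) has the form
$\alpha\otimes f=(1_V\otimes f)\,h\,(1_U\otimes f)$, with
$h:U\otimes X\to V\otimes Y$. Therefore $\alpha\otimes1_Y-h(1_U\otimes f)$
takes values in $V\otimes\ker f$, and $\alpha\otimes1_X-(1_V\otimes f)h$ factors
through $U\otimes\coker f$. These two maps and $h$ form the required homotopy.

(b) The morphism $z:V^*\otimes U\to\one$ corresponding to $\alpha$ is non-zero,
hence an epimorphism. So $z\otimes1_H$ is an epimorphism onto $H$, and it is
zero. \qedbox

We now introduce division. The construction adapts the fractions used in
\cite{OS} for rigid categories, and takes arbitrary non-zero morphisms as
denominators. Let $\A$ be an integral symmetric category. For objects $A,B$,
consider pairs
\[
(\varphi,\alpha),\qquad 0\neq\alpha:U\to V,\qquad
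\varphi:U\otimes A\to V\otimes B.
\]
We call $U\to V$ the auxiliary leg and use the leg notation familiar from
$R$-matrices. Subscripts label different auxiliary legs, and the symmetries
needed to reorder them are understood. Define
\begin{equation}
(\varphi,\alpha)\sim(\varphi',\alpha')\quad\Longleftrightarrow\quad
\alpha'_2\,\varphi_1=\alpha_1\,\varphi'_2 ,
\label{sim}
\end{equation}
where both sides are morphisms $U\otimes U'\otimes A\to V\otimes V'\otimes B$.
This relation is symmetric. It is also transitive: if moreover
$(\varphi',\alpha')\sim(\varphi'',\alpha'')$, then
\[
\alpha'_2\alpha''_3\varphi_1=\alpha_1\alpha''_3\varphi'_2
=\alpha'_2\alpha_1\varphi''_3,
\]
and integrality cancels the tensor factor $\alpha'_2$. A pair that is related
to itself will be called a {\em fraction}, and its class is written
$\varphi/\alpha$. The class does not change if we replace $U,V$ by isomorphic
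objects, or tensor both members with the same non-zero morphism. Put
\begin{equation}
\frac{\psi}{\beta}\circ\frac{\varphi}{\alpha}
=\frac{\psi_2\,\varphi_1}{\alpha_1\beta_2},\qquad
\frac{\varphi}{\alpha}\otimes\frac{\psi}{\beta}
=\frac{\varphi_1\otimes\psi_2}{\alpha_1\beta_2},\qquad
\frac{\varphi}{\alpha}+\frac{\psi}{\beta}
=\frac{\beta_2\varphi_1+\alpha_1\psi_2}{\alpha_1\beta_2}.
\label{ops}
\end{equation}
These operations on pairs respect (\ref{sim}). For composition this is the
identity
$(\beta'_4\psi_2)(\alpha'_3\varphi_1)=(\beta_2\psi'_4)(\alpha_1\varphi'_3)$, and
the other two cases follow by the same substitution. In particular, they take
fractions to fractions.

We obtain a symmetric category $\B$ with the same objects as $\A$. Each axiom
reduces to the corresponding one in $\A$ once both sides are put over a common
denominator. Since $\varphi/\alpha=0$ only for $\varphi=0$, the category $\B$ is
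integral and $f\mapsto f/1_\one$ is a faithful $\otimes$-functor $\A\to\B$. The
defining property of a fraction says exactly that
\begin{equation}
\alpha\otimes(\varphi/\alpha)=\varphi\qquad\mbox{in }\B.
\label{div}
\end{equation}

The category $\B$ is {\em closed under division}: if a pair $(\varphi,\alpha)$
of morphisms of $\B$ is related to itself, then $\varphi=\alpha\otimes f$ for a
unique $f$ in $\B$. Indeed, by (\ref{div}) there is $\gamma\neq0$ in $\A$ such
that $\gamma\otimes\varphi$ and $\gamma\otimes\alpha$ lie in $\A$. They form a
fraction $f$ with $\gamma\otimes\alpha\otimes f=\gamma\otimes\varphi$, and
$\gamma$ can be cancelled. Uniqueness also follows by cancellation. In
particular
\begin{equation}
K(\A):=\End_\B(\one)
=\{\varphi/\alpha\;:\;\alpha\neq0,\ \alpha\otimes\varphi=\varphi\otimes\alpha\}
\label{field}
\end{equation}
is a field extension of $k$.

Recall from \cite{JSV} that a {\em trace} on a symmetric category is a family
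of maps $\Tr_X:\Hom(X\otimes A,X\otimes B)\to\Hom(A,B)$, natural in $A$ and $B$,
such that
\begin{gather}
\Tr_X(f\otimes h)=\Tr_X(f)\otimes h,\qquad \Tr_X(\sigma_{X,X})=1_X,
\label{tr1}\\
\Tr_\one(f)=f,\qquad \Tr_{X\otimes X'}=\Tr_{X'}\circ\Tr_X,
\label{tr2}\\
\Tr_X\bigl((g\otimes1_B)f\bigr)=\Tr_{X'}\bigl(f(g\otimes1_A)\bigr),
\label{tr3}
\end{gather}
where in the last line $f:X\otimes A\to X'\otimes B$ and $g:X'\to X$. The
following lemma is the step that replaces rigidity.

\stmt{Lemma 4} {\em If $\A$ is additive, integral and Schur-finite, then $\B$
has a $k$-linear trace.}

\pf A {\em datum} for $X$ will be a triple $0\neq\alpha:U\to V$,
$\pi:U\to Z\otimes X$, $\iota:Z\otimes X\to V$ such that
\begin{equation}
(\iota\otimes1_X)(1_Z\otimes\sigma_{X,X})(\pi\otimes1_X)=\alpha\otimes1_X.
\label{datum}
\end{equation}
Every object has a datum, by Lemma 2 applied to $1_X$. For
$f:X\otimes A\to X\otimes B$ in $\B$, put
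\[
\langle f\rangle=(\iota\otimes1_B)(1_Z\otimes f)(\pi\otimes1_A)
:U\otimes A\to V\otimes B .
\]
Let $(\alpha',\pi',\iota')$ be a datum for $X'$, with bracket
$\langle\ \rangle'$. For $f$ and $g$ as in (\ref{tr3}) we claim that
\begin{equation}
\alpha'_2\,\bigl\langle(g\otimes1_B)f\bigr\rangle_1
=\alpha_1\,\bigl\langle f(g\otimes1_A)\bigr\rangle'_2 .
\label{key}
\end{equation}

To prove this, build a morphism $\Omega:U\otimes U'\otimes A\to V\otimes
V'\otimes B$ out of six maps. First $\pi$ and $\pi'$ produce $Z\otimes X$ and
$Z'\otimes X'$. Next $f$ acts on this $X$ and on $A$, while $g$ acts on this
$X'$. Finally $\iota$ acts on $Z$ and on the $X$ produced by $g$, while
$\iota'$ acts on $Z'$ and on the $X'$ produced by $f$. Maps acting on different
tensor factors commute, so the six maps may be applied in either of the orders
\[
\pi,\ f,\ \pi',\ \iota',\ g,\ \iota
\qquad\mbox{or}\qquad
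\pi',\ g,\ \pi,\ \iota,\ f,\ \iota' .
\]
In the first order, the consecutive maps $\pi',\iota'$ absorb the $X'$ produced
by $f$ and leave the $X'$ produced by $\pi'$. This is the left-hand side of
(\ref{datum}) for $X'$. Replacing it by $\alpha'\otimes1_{X'}$ turns $\Omega$
into the left-hand side of (\ref{key}). In the second order, the consecutive
maps $\pi,\iota$ can likewise be replaced by $\alpha\otimes1_X$, and we get the
right-hand side. The claim follows.

Take $X'=X$ and $g=1_X$ in (\ref{key}). It shows that the pairs
$(\langle f\rangle,\alpha)$ obtained from any two data for $X$, equal or not,
are related. As $\B$ is closed under division, there is a unique morphism
$\Tr_X(f)$ with
\begin{equation}
\alpha\otimes\Tr_X(f)=\langle f\rangle ,
\label{trace}
\end{equation}
and it does not depend on the datum.

Linearity, naturality in $A,B$ and the first identity in (\ref{tr1}) hold for
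the bracket, and hence for $\Tr_X$ after cancelling $\alpha$. The second
identity in (\ref{tr1}) is (\ref{datum}). Identity (\ref{tr3}) is (\ref{key})
after cancelling $\alpha\otimes\alpha'$. Identity maps form a datum for $\one$,
which gives $\Tr_\one(f)=f$. Finally, tensoring the equations (\ref{datum}) for
$X$ and $X'$ shows that
$(\alpha\otimes\alpha',\pi\otimes\pi',\iota\otimes\iota')$, with its factors
reordered, is a datum for $X\otimes X'$. Its bracket is $\langle\ \rangle$
followed by $\langle\ \rangle'$. This proves the second identity in
(\ref{tr2}). \qedbox

We can now state the embedding theorem.

\stmt{Theorem} {\em Let $\A$ be an integral Schur-finite symmetric category
over an arbitrary field $k$. There is a faithful $\otimes$-functor
$F:\A\to\T$, where $\T$ is a tensor category of moderate growth over $K(\A)$.
If $\A$ is abelian and its tensor product is exact, then $F$ is exact.}

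\pf {\em Adjoining duals.} Passing to the additive envelope preserves
integrality and, by Lemma 1, Schur-finiteness. It also preserves the field
$K=K(\A)$, since a scalar fraction of two matrices equals the fraction of any
pair of corresponding entries with non-zero denominator. So we may assume that
$\A$ is additive, and Lemma 4 gives a trace on $\B$.

By the theorem of Joyal, Street and Verity \cite{JSV}, a symmetric category
$\B$ with a trace has a fully faithful $\otimes$-functor to a rigid symmetric
category whose objects are the $A\otimes B^*$ with $A,B\in\B$, and in which
\[
\Hom(A\otimes B^*,A'\otimes B'^*)=\Hom_\B(A\otimes B',A'\otimes B).
\]
Composition is given by the trace, so it is bilinear. The tensor product of
morphisms is that of $\B$, up to reordering of factors. Let $\R$ be the additive
envelope of this category. It is rigid and integral, and it is Schur-finite by
Lemma 1. Division in $\B$ shows that, for $z,\varphi:Z\to\one$ in $\R$,
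\begin{equation}
z\neq0,\quad z\otimes\varphi=\varphi\otimes z
\qquad\Longrightarrow\qquad\varphi\in Kz .
\label{scalars}
\end{equation}
It remains to map $\R$ to a tensor category. In characteristic zero this is the
setting of \cite{OS}. We give an argument that works over any field.

\medskip
{\em An abelian category with simple unit.} Let $\mathcal P$ be the category of
linear functors from $\R^{\rm op}$ to $k$-vector spaces, with Day's convolution
product. It is abelian and symmetric with right exact $\otimes$, and the Yoneda
embedding of $\R$ is a $\otimes$-functor. Say that $z:Z\to\one$ in $\R$
{\em kills} $M\in\mathcal P$ if $z\otimes1_M=0$, and that $M$ is {\em torsion} if
some $z\neq0$ kills it. Subobjects and quotients of torsion objects are torsion.
An extension of objects killed by $z$ and $z'$ is killed by $z\otimes z'\neq0$.
So we can form the Serre quotient $\M$ of $\mathcal P$ by the torsion objects.

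A morphism $u:M\to M'$ has torsion kernel and cokernel if and only if there are
$z\neq0$ and $v:Z\otimes M'\to M$ with
\begin{equation}
uv=z\otimes1_{M'},\qquad v\,(1_Z\otimes u)=z\otimes1_M .
\label{quasi}
\end{equation}
Indeed, (\ref{quasi}) implies that $z$ kills both. Conversely, let $z_1$ kill
$\coker u$ and let $z_2$ kill $\ker u$. Then $z_1\otimes1_{M'}$ induces a map
$Z_1\otimes M'\to\im u$, and $z_2\otimes1_M$ induces a map
$Z_2\otimes\im u\to M$. Combining them gives $v$, with $z=z_2\otimes z_1$.
Condition (\ref{quasi}) survives tensoring with any object. Hence $\M$ inherits
a symmetric monoidal structure, again right exact.

An object $X\in\R$ has no non-zero torsion subobject in $\mathcal P$. Such a
subobject would contain the image of a non-zero morphism $g$ of $\R$, and we
would have $z\otimes g=0$. Thus $\R\to\M$ is faithful. Every non-zero subobject
of $\one$ contains the image of some $z\neq0$, and $z$ kills $\coker z$. Thus
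$\one$ is simple in $\M$.

It follows that an endomorphism of $\one$ in $\M$ is represented by a map
$\im z\to\one$. Let $\varphi:Z\to\one$ be its composite with $Z\to\im z$. The
maps $z\otimes1_Z$ and $1_Z\otimes z$ become equal after composing with
$Z\to\im z$, so $z\otimes\varphi=\varphi\otimes z$. By (\ref{scalars}) we get
$\End_\M(\one)=K$.

\medskip
{\em Kernels and cokernels.} Let $\mathcal D\subset\M$ consist of the
dualizable Schur-finite objects. It contains $\R$, and by Lemma 1 it is closed
under sums, tensor products and duals. Let $f:Y\to X$ be a morphism in
$\mathcal D$, let $M\in\M$, and let $H$ be a homology object of $E_f\otimes M$.
Lemma 3(a) and the flatness of $U,V$ give $\alpha\otimes1_H=0$. So $H=0$ by
Lemma 3(b). Therefore
\begin{equation}
E_f\otimes M\ \mbox{ is exact for all $f$ in $\mathcal D$ and all $M\in\M$.}
\label{pure}
\end{equation}

Let $q:X\to Q$ be the cokernel of $f$, and let $i:N\to X^*$ be the kernel of
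$f^*$. The evaluation of $X$ induces a map $N\otimes Q\to\one$. The composite
$\one\to X\otimes X^*\to Q\otimes X^*$ is annihilated by $1_Q\otimes f^*$,
because $qf=0$. By (\ref{pure}) for $f^*$, it factors through a map
$\one\to Q\otimes N$. The two duality identities for $Q$ and $N$ can be checked
after composing with the epimorphism $q$ and the monomorphism $i$ respectively.
They then become the duality identities of $X$.

So $Q$ is dualizable, with dual $N$. It is Schur-finite because
$X^{\otimes n}\to Q^{\otimes n}$ is an epimorphism. Applying this to $f^*$ shows
that $\ker f=(\coker f^*)^*$ also lies in $\mathcal D$.

Let $\T$ be the smallest full subcategory of $\mathcal D$ that contains $\R$
and is closed under sums, tensor products, duals, kernels and cokernels. It is
essentially small, abelian and rigid, and its unit is simple with endomorphism
field $K$. It is integral by Lemma 3(b). We take for $F$ the composite of the
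faithful functors $\A\to\B\to\R\to\T$.

\medskip
{\em Growth.} Suppose that $M\in\T$ has a filtration with non-zero quotients
$M_1,\dots,M_m$. The induced filtration of $M^{\otimes m}$ is stable under $S_m$
and has associated graded object $(\bigoplus_jM_j)^{\otimes m}$. Different
permutations send its non-zero summand $M_1\otimes\dots\otimes M_m$ to different
summands. Hence $\dim P_m(M)=m!$. For $M=X^{\otimes n}$, Lemma 1 gives
\[
(m/e)^m\le m!\le c^{nm},
\]
with $c$ depending only on $X$. So $X^{\otimes n}$ has length at most $e\,c^n$,
and $\T$ is a tensor category of moderate growth.

\medskip
{\em Exactness.} Let $\A$ be abelian with exact $\otimes$, and let $f$ be any
morphism of $\A$. Apply $F$ to the homotopy of Lemma 3(a). We get
$F(\alpha)\otimes1_H=0$ for each homology object $H$ of $F(E_f)$. As
$F(\alpha)\neq0$, Lemma 3(b) gives $H=0$. Thus $F$ preserves kernels and
cokernels. \qedbox

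In characteristic zero the two hypotheses are also necessary, and they give a
complete criterion.

\stmt{Corollary 1} {\em Let $\mathrm{char}\,k=0$. A symmetric category has a
faithful $\otimes$-functor to $\sVec_L$, for some field $L\supset k$, if and only
if it is integral and Schur-finite. One can take for $L$ the algebraic closure
of $K(\A)$.}

\pf The category $\sVec_L$ is integral, and each of its objects is annihilated
by a Young symmetrizer. This proves necessity.

Conversely, take $\T$ as in the theorem, and let $L$ be the algebraic closure of
$K$. Since $\one$ is simple, $\Hom(\one,M)\otimes_K\one\to M$ is a monomorphism
for every $M\in\T$. By rigidity and exactness of $\otimes$, the maps
\[
\Hom(U,V)\otimes_K\Hom(U',V')\to\Hom(U\otimes U',V\otimes V')
\]
are therefore injective. Let $\T_L$ be obtained from $\T$ by tensoring all
morphism spaces with $L$ over $K$. It is Schur-finite, and this injectivity shows
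that it is integral with $K(\T_L)=L$. By the theorem it maps faithfully to a
tensor category of moderate growth over $L$, to which Deligne's theorem applies.
\qedbox

For abelian categories we recover the full statement of Deligne's theorem, with
monoids in place of groups. An affine supermonoid scheme $G$ is the spectrum of
a commutative super bialgebra. Let $\epsilon\in G(k)$ satisfy $\epsilon^2=1$ and
induce the parity automorphism of $G$ by conjugation. We write
$\Rep(G,\epsilon)$ for the category of finite dimensional super representations
on which $\epsilon$ acts as the parity operator.

\stmt{Corollary 2} {\em Let $k$ be algebraically closed. Let $\C$ be an abelian
symmetric category with exact $\otimes$, finite dimensional morphism spaces and
objects of finite length. The following are equivalent:

{\rm(i)} $\C$ has moderate growth, and $X\otimes Y\neq0$ whenever $X,Y\neq0$;

{\rm(ii)} $\C$ has an exact faithful $\otimes$-functor to a tensor category of
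moderate growth over $k$.

\noindent
If $\mathrm{char}\,k=0$, they are also equivalent to:

{\rm(iii)} $\C\simeq\Rep(G,\epsilon)$ as a symmetric category, for some affine
supermonoid scheme $G$ over $k$.}

\pf An exact faithful functor does not decrease lengths, so (ii) implies (i).
Clearly (iii) implies (ii).

Assume (i). Then $\C$ is integral, because $\im(f\otimes g)=\im f\otimes\im g$.
It is Schur-finite, because $\dim\End(X^{\otimes n})$ is at most the square of
the length of $X^{\otimes n}$, which is eventually less than $n!$. To obtain
(ii) from the theorem, we must show that $K(\C)=k$.

Let $\varphi,\alpha:U\to V$ satisfy $\alpha\otimes\varphi=\varphi\otimes\alpha$
with $\alpha\neq0$. If $q$ is the cokernel of $\alpha$, then
$q\varphi\otimes\alpha=0$, so $\im\varphi\subset\im\alpha$. In the same way
$\varphi$ vanishes on $\ker\alpha$. Hence $\varphi$ is induced by an endomorphism
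$\theta$ of $\im\alpha$. Choose $\lambda\in k$ such that $\theta-\lambda$ is not
invertible. If $\varphi-\lambda\alpha$ were non-zero, the same argument with the
roles exchanged would give $\im\alpha\subset\im(\varphi-\lambda\alpha)$. Then
$\theta-\lambda$ would be a surjective endomorphism of an object of finite
length, hence invertible. So $\varphi=\lambda\alpha$.

In characteristic zero, (ii) and Deligne's theorem give an exact faithful
$\otimes$-functor $\omega:\C\to\sVec_k$. The remaining reconstruction is standard
\cite{Sa} and needs no duals in $\C$. The functor $\omega$ identifies $\C$ with
the finite dimensional comodules over its coalgebra $O$ of matrix coefficients.
The parity operators define $\epsilon\in O^*$, which grades $O$ and every
comodule. The monoidal structure of $\omega$ makes $O$ a super bialgebra, and it
is commutative because $\omega$ preserves the symmetry. This gives (iii) with
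$G=\mathrm{Spec}\,O$. \qedbox

We now return to the YBE, with $k$ algebraically closed of characteristic zero.
The finite dimensional comodules of any cotriangular bialgebra satisfy (i),
since length is bounded by dimension. So they form a category
$\Rep(G,\epsilon)$. For Hopf algebras this follows from Deligne's theorem (see
also \cite{EG}); the antipode is now seen to be unnecessary. The equivalence
need not preserve dimensions, as the examples of \cite{Gu} already show.

Next let $\sigma$ be any solution of (\ref{ybe}) on a finite dimensional space
$W$. Consider the linear maps $W^{\otimes r}\to W^{\otimes s}$ that commute with
braiding past a further copy of $W$. They are the morphisms of a symmetric
category $\A$, whose tensor product is the usual one of linear maps. It is
therefore integral with $K(\A)=k$, and it is Schur-finite because
$(\dim W)^{2n}<n!$ for large $n$. By Corollary 1, all these maps can be realized
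as even maps between the tensor powers of one finite dimensional super vector
space over $k$. Under this realization $\sigma$ becomes the graded flip, and no
linear relation among composites is lost or gained. For instance, every finite
dimensional generalized Lie algebra in the sense of \cite{Gu} satisfies exactly
the same multilinear identities as some finite dimensional Lie superalgebra,
whether or not $\sigma$ is skew-invertible.

The simplest case of (\ref{trace}) is familiar. Suppose that the
antisymmetrizer $a_{d+1}$ vanishes on $X^{\otimes(d+1)}$ and that $a_d$ does not
vanish on $X^{\otimes d}$. Then for $f\in\End(X)$ we get
\[
a_d\otimes\Tr_X(f)=(f_1+\dots+f_d)\,a_d ,
\]
which defines the trace by the action on the top exterior power. Lemma 4 extends
this to objects that have no top exterior power, and to partial traces.

Neither condition in (i) can be dropped. Graded vector spaces concentrated in
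degrees $0$ and $1$, with the degree $2$ part of each tensor product discarded,
have moderate growth but contain a non-zero $X$ with $X\otimes X=0$. Polynomial
functors in characteristic zero have no zero divisors, but $kS_n$ acts faithfully
on the $n$th tensor power of the identity functor. Finally, in characteristic
$p$ we have not identified a universal target. There Corollary 2 reduces the
question to the rigid case: the conjecture of \cite{BEO}, as stated for tensor
categories, implies the same statement for all the categories in (i).

\end{document}
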